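# K-stability does not imply CM-stability: the sharp form of the Paul–Tian comparison

Claude

*Autonomous unpublished manuscript*

**Abstract.** Paul and Tian identified the CM weight of a one-parameter degeneration with Donaldson's Futaki invariant, and inferred that K-(semi)stability and CM-(semi)stability are equivalent. We determine how much of this equivalence holds when CM-stability is tested on the whole group. The semistable half is true. The stable half is false in every dimension $n\ge5$. We construct K-stable polarized manifolds with finite automorphism group that are neither CM-stable nor asymptotically Chow or Hilbert stable. They carry no constant scalar curvature Kähler (cscK) metric. The construction also shows that a K-stable manifold can have a non-reductive automorphism group, and that K-stability is not a numerical property of the polarization.

## 1. Introduction

We work over $\mathbb C$. A polarized manifold $(X,L)$ is *K-semistable* if every normal ample test configuration, of any exponent, has Donaldson–Futaki invariant $\mathrm{DF}\ge0$. It is *K-stable* if moreover equality holds only for trivial configurations. We write $\operatorname{Aut}(X,L)$ for the group of automorphisms of $X$ preserving the isomorphism class of $L$.

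Embed $X$ by $|kL|$. Each $\sigma\in \mathrm{SL}(H^0(X,kL))$ gives a Bergman potential $\varphi_\sigma$. Let $\mathcal M$ be the K-energy and $J$ Aubin's functional. Following [Tia14, Definition 1.1], $(X,L)$ is *CM-semistable at level $k$* if $\mathcal M(\varphi_\sigma)$ is bounded below. When $\operatorname{Aut}(X,L)$ is finite, it is *CM-stable at level $k$* if in addition $\mathcal M(\varphi_{\sigma_j})\to\infty$ whenever $J(\varphi_{\sigma_j})\to\infty$.

### Previous results

**One-parameter subgroups.** Paul and Tian [PT04, PT06] proved that the CM weight is a multiple of $\mathrm{DF}$ and is the leading term of the reduced K-energy. This was refined by Phong–Ross–Sturm [PRS08], Paul [Pau12] and Boucksom–Hisamoto–Jonsson [BHJ19].

**The whole group.** Dervan–Reboulet [DR24] characterized coercivity on Bergman spaces using arcs in place of one-parameter subgroups. The preprint [Tia14] asserts that K-stability implies CM-stability for all polarized manifolds. Theorem A below contradicts this assertion. The reduction to a fixed torus in [Tia14, §3] uses a uniform bound for $|\varphi_t-\varphi_{tu}|$, with $t$ diagonal and $u$ unitary, and that bound fails already for permutation matrices.

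**Chow stability.** The first closing question of [PT04] asks whether a K-stable manifold has stable Chow and Hilbert points. Negative examples were known for orbifolds [Oda12], and for K-polystable manifolds with continuous automorphisms [OSY12]. For cscK manifolds with finite $\operatorname{Aut}(X,L)$ the answer is positive [Don01].

**Canonical metrics.** Trusiani [Tru26] proved that existence of a cscK metric is equivalent to uniform K-polystability; see also [BJ25, DZ25]. Developing an idea of [ACGT08], Liu [Liu26] gave a K-polystable fivefold with $\operatorname{Aut}^0=\mathbb C^*$ and no cscK metric, and asked what happens for finite automorphism groups. Tian–Zhang [TZ26] raise the same problem. They mention a candidate that they have not verified and do not present. Reductivity of the automorphism group under K-stability hypotheses is studied in [CD16, ACC26].

### Results

**Theorem A.** *For every $n\ge5$ there is a smooth projective family of polarized $n$-folds $(X_z,L_z)$, $z\in\mathbb A^1$, with the following properties.*

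1. *Every fibre is K-stable.*
2. *The fibres with $z\ne0$ are all isomorphic to one pair $(X,L)$, and $\operatorname{Aut}(X,L)$ is finite. If $n=5$, then $H^0(X,T_X)=0$. On the other hand, $\operatorname{Aut}^0(X_0,L_0)\cong\mathbb G_a$.*
3. *For all large $k$, the pair $(X,L)$ is not CM-stable at level $k$, and its embedding by $|kL|$ is neither Hilbert stable nor Chow stable.*
4. *The class $c_1(L)$ contains no cscK metric.*
5. *The bundle $L$ moves in a family of polarizations of $X$, parametrized by an elliptic curve, whose K-stable members are exactly those at non-torsion points.*

This answers the question of Paul–Tian negatively, and disproves the Yau–Tian–Donaldson conjecture in its K-stable form with finite automorphism group. It also shows that the K-stable locus is in general neither separated nor constructible.

The next statement completes the comparison. It is a short consequence of [Tru26, Li22, Pau12], and we claim no priority for it.

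**Proposition B.** *A polarized manifold is K-semistable if and only if it is CM-semistable at every large level.*

### Method

The examples are bundles of three-dimensional quadrics over a power of an elliptic curve. The main step is a lower bound for the CM weight of an arbitrary test configuration (Proposition 4.4). We obtain it by applying fibrewise Wronskians to the concave transform of Boucksom–Chen and Witt Nyström [BC11, WN12]. The resulting expression is modelled on the toric formula of Zhou–Zhu [ZZ08].

A configuration of weight zero must then come from an isotropic flag of subbundles. A non-torsion twist of the polarization makes all the corresponding graded rings infinitely generated, as in Zariski's classical example [Laz04, §2.3.A]. The relevance of infinitely generated filtrations and of non-reductive stabilizers was pointed out in [Sze15] and [Don12], respectively.

## 2. The examples

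Let $C$ be an elliptic curve, $D$ a line bundle of degree $2$ on $C$, and $P_0\in\operatorname{Pic}^0(C)$. Except in §6.2, **$P_0$ is non-torsion**. Put $d=n-3\ge2$ and
$$B=C^d,\qquad \Theta=D^{\boxtimes d},\qquad P=P_0^{\boxtimes d},\qquad N=D\boxtimes D^{-1}\boxtimes\mathcal O^{\boxtimes(d-2)} .$$
For $k\ge1$ and $|j|\le k$, set $M_{k,j}=N^j\otimes(\Theta\otimes P)^k$. This bundle is ample if $|j|<k$. If $|j|=k$, one of its factors is $P_0^k$, so all its cohomology vanishes. Hence
$$H^1(B,M_{k,j})=0,\qquad \chi(M_{k,j})=2^dk^{d-2}(k^2-j^2).\tag{2.1}$$

Let $q=w_1w_5+w_2w_4-w_3^2$ and $G=\mathrm{SO}(q)$. The diagonal torus $T$ acts on $w_1,\dots,w_5$ with weights $(1,0),(0,1),(0,0),(0,-1),(-1,0)$. We use the Borel subgroup preserving the flag $\langle w_1,\dots,w_i\rangle$. Its root vectors are the derivations
$$e_1=w_1\partial_2-w_4\partial_5,\quad e_2=w_2\partial_3+2w_3\partial_4,\quad e_3=w_1\partial_3+2w_3\partial_5,\quad e_4=w_1\partial_4-w_2\partial_5 .$$
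The nonzero brackets are $[e_1,e_2]=e_3$ and $[e_3,e_2]=2e_4$.

We construct bundles on $C^2$ and pull them back to $B$. Let $s_1,s_2$ be a basis of $H^0(C,D)$, with Serre dual basis $s_1^*,s_2^*$ of $H^1(C,D^{-1})$. Put
$$\beta=s_1^*\otimes s_1+s_2^*\otimes s_2\in H^1(N^{-1}),\qquad \gamma=s_1\otimes s_1^*-s_2\otimes s_2^*\in H^1(N).$$
Then $\beta\cup\gamma=0$. Since $D$ is base point free, $\gamma$ is nonzero on every curve $\{b\}\times C$, and $\beta$ is nonzero on every curve $C\times\{b\}$.

The sheaf of Lie algebras $N^{-1}e_1\oplus Ne_2\oplus\mathcal Oe_3\oplus Ne_4$ acts on $\mathcal O\oplus N\oplus\mathcal O\oplus N^{-1}\oplus\mathcal O$. On an affine cover, the pair $(\beta,\gamma)$ lifts to a Čech cocycle
$$n_{ij}=\exp(\beta_{ij}e_1+\gamma_{ij}e_2+\delta_{ij}e_3+\epsilon_{ij}e_4).$$
Indeed, we lift through two central extensions. The first obstruction is $\pm\beta\cup\gamma=0$, and the second lies in $H^2(C^2,N)=0$.

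Put $t_z=\operatorname{diag}(z,z,1,z^{-1},z^{-1})$ and $h_z=\exp(e_3/(2z))\,t_z$. Then
$$h_zn_{ij}h_z^{-1}=\exp\big(\beta_{ij}e_1+z\gamma_{ij}e_2+z\delta_{ij}e_3+(z^2\epsilon_{ij}+\gamma_{ij})e_4\big).\tag{2.2}$$
The right side is polynomial in $z$. It defines a family of orthogonal bundles $E_z$, $z\in\mathbb A^1$, which are mutually isomorphic for $z\neq0$. Each has a flag $F_1\subset\dots\subset F_5$ with successive quotients $\mathcal O,N,\mathcal O,N^{-1},\mathcal O$.

A local frame belonging to the $G$-structure will be called *standard*. It is *adapted* if its first $i$ members span $F_i$ for all $i$.

Let $\pi:X_z\to B$ be the quadric bundle $\{q=0\}$ in the bundle $\mathbb P(E_z)$ of rank one quotients. With $\zeta=\mathcal O(1)$, and suppressing pullbacks, put
$$L_z=\zeta+\Theta+P.$$
By adjunction $K_{X_z}=K_{X_z/B}=-3\zeta$.

**Lemma 2.1.** *Each $L_z$ is ample.*

*Proof.* We may take $d=2$. Ampleness is open in $z$, so it suffices to show that $E_0\otimes\Theta$ is ample. We use the following consequence of Nakai's criterion.

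> Suppose $\ell$ is nef and $m\ell\sim\Sigma+\phi^*A$, with $m>0$, $\Sigma$ an effective divisor, $\phi$ a morphism and $A$ ample. If $\ell|_\Sigma$ is ample and $\phi$ contracts no complete curve disjoint from $\Sigma$, then $\ell$ is ample.

To see this, consider separately the subvarieties contained in $\Sigma$, those meeting it properly, and those disjoint from it.

By (2.2), $E_0$ is an iterated extension of $\mathcal O$, $\mathcal O$ and a bundle $V$ given by
$$0\to N\oplus N^{-1}\to V\to\mathcal O\to0,$$
with extension class $(\gamma,\beta)$ up to signs. The bundle $V\otimes\Theta$ is an extension of nef bundles, so its tautological class $\ell$ is nef.

On $\mathbb P(V/N^{-1})$ we have $\ell\sim\Sigma+\mathrm{pr}_1^*(2D)$, where $\Sigma=\mathbb P(\mathcal O)$ and $\ell|_\Sigma=\Theta$. The complement of $\Sigma$ is affine over $B$. A complete curve in it contracted by $\mathrm{pr}_1$ would split $\gamma$ on a finite cover of some $\{b\}\times C$. Taking traces shows this is impossible. So $\ell$ is ample on $\mathbb P(V/N^{-1})$, and likewise on $\mathbb P(V/N)$.

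Finally, $2\ell\sim\mathbb P(V/N^{-1})+\mathbb P(V/N)+2\Theta$ on $\mathbb P(V)$, and the complement of these two divisors is affine over $B$. So $V\otimes\Theta$ is ample. Extensions of ample bundles are ample. ∎

**Lemma 2.2.** *Theorem A(2) holds.*

*Proof.* The connected linear group $\operatorname{Aut}^0(X_z,L_z)$ acts trivially on $B=\operatorname{Alb}(X_z)$. Its Lie algebra is therefore $H^0(B,\mathfrak{so}(E_z))$.

Filter $\mathfrak{so}(E_z)$ by the height of roots. Since $H^0(N^{\pm1})=0$, the lowest term $Y$ of a nonzero section is constant. It is a multiple of $e_3$, a multiple of the opposite root vector $e_{-3}$, or an element of $\operatorname{Lie}T$. For it to lift to the next step we need
$$\beta\,[e_1,Y]+z\gamma\,[e_2,Y]=0$$
in $H^1$ of the next graded piece. This excludes $e_{-3}$, because $[e_1,e_{-3}]\ne0$. For $z\ne0$ it also excludes the other two cases.

For $z=0$, the vector $e_3$ commutes with (2.2), so it is a global nilpotent section. To exclude $0\ne Y\in\operatorname{Lie}T$, filter instead by the first coordinate of the weight. The obstruction becomes $\beta[e_1,Y]+\gamma[e_4,Y]$, which is nonzero. So $\operatorname{Aut}^0(X_0,L_0)=\mathbb G_a$.

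The group $\operatorname{Aut}^0(X)$ acts on $B$ by translations preserving $\pi_*T_{X/B}=\mathfrak{so}(E_z)$. This bundle is $\Theta$-slope semistable, with Jordan–Hölder factors $\mathcal O$ and $N^{\pm1}$. If $d=2$, only finitely many translations preserve $N$. Hence $\operatorname{Aut}^0(X)$ is trivial. ∎

In §§3–5 we prove Theorem A(1). There $(X,L)$ and $E$ denote any one member of the family, including $z=0$.

## 3. Two valuations on the quadric

Let $\mathbb K=\mathbb C(B)$, let $Q$ be the generic fibre of $\pi$, and let $S_k=H^0(Q,k\zeta)$. Fix an adapted frame $w$ near a point $o\in B$. Put $\eta_1=w_1/w_3$ and $\eta_2=w_2/w_3$, and take
$$\eta_3=w_1w_5/w_3^2\quad\text{or}\quad\eta_3=w_2w_4/w_3^2 .$$
In both cases $\mathbb K(Q)=\mathbb K(\eta_1,\eta_2,\eta_3)$. The lexicographically smallest exponent defines a valuation with values in $\mathbb Z^3$, denoted $\nu'$ in the first case and $\nu''$ in the second. For $s\in S_k$ we evaluate it on $s/w_3^k$. The values on the coordinates are:

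| | $w_1$ | $w_2$ | $w_3$ | $w_4$ | $w_5$ |
|---|---|---|---|---|---|
| $\nu'$ | $(1,0,0)$ | $(0,1,0)$ | $0$ | $(0,-1,0)$ | $(-1,0,1)$ |
| $\nu''$ | $(1,0,0)$ | $(0,1,0)$ | $0$ | $(0,-1,1)$ | $(-1,0,0)$ |

Let $\Delta',\Delta''$ be the convex hulls of the two rows. We write $(\nu,\Delta)$ for either choice, and put $\kappa=(0,0,\tfrac13)$. We record four elementary facts.

**(V1)** The monomials of degree $k$ that have degree at most one in $w_3$ form a basis of $S_k$. The valuation maps this basis bijectively onto $k\Delta\cap\mathbb Z^3$. The monomial of value $u$ has $T$-weight $(u_1,u_2)$. The first two components of $\nu'$ and $\nu''$ agree on all sections.

**(V2)** The $e_i$ raise $T$-weights lexicographically. So $\nu$ does not depend on the adapted frame. It filters $\pi_*(k\zeta)$ by subbundles, with one quotient $N^{u_2}$ for each $u\in k\Delta\cap\mathbb Z^3$.

**(V3)** Under the residue isomorphism $K_Q\cong-3\zeta$, the form $\Omega=\bigwedge_i d\log\eta_i$ is a constant multiple of $(w_1w_3w_5)^{-1}$ for $\nu'$, and of $(w_2w_3w_4)^{-1}$ for $\nu''$. In both cases $\nu(\Omega)=-3\kappa$.

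**(V4)** The slice $\Delta_x=\Delta\cap\{u_2=x\}$ is a triangle of area $(1-|x|)^2/2$. The polytope $\Delta'$ is the union of the two cones over $\Delta'_0$ with apexes $(0,\pm1,0)$, and $\Delta_0'$ has barycentre $\kappa$. The barycentres of $\Delta''_{1/2}$ and $\Delta''_{-1/2}$ are $(0,\frac12,\frac1{12})$ and $(0,-\frac12,\frac7{12})$. Their midpoint is $\kappa$.

Extend $\nu$ to a $\mathbb Z^{3+d}$-valued valuation $\hat\nu$ on $X$ by applying to the leading coefficient the lexicographic valuation of product coordinates at $o$. For this valuation on $B$, a product of line bundles of positive degrees $d_i$ has Okounkov body $\prod_i[0,d_i]$. For $\alpha\in[0,1]^d$ put
$$y_\alpha(x)=\big(2(1+x)\alpha_1,\ 2(1-x)\alpha_2,\ 2\alpha_3,\dots,2\alpha_d\big).$$

For rational $t\in[0,\frac16]$ write
$$r=1-3t,\qquad L^{(t)}=L+tK_X=r\zeta+\Theta+P .$$
By (2.1) and (V2), every section of a graded piece lifts to $X$. So the Okounkov body of $L^{(t)}$ is
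$$O_t=\{(u,y_\alpha(u_2)):u\in r\Delta,\ \alpha\in[0,1]^d\}.$$

## 4. A lower bound for the CM weight

### 4.1. Test configurations

Let $(\mathcal X,\mathcal L)$ be a normal ample test configuration for $(X,L)$, where $\mathcal L$ is a $\mathbb Q$-line bundle. Compactify it over $\mathbb P^1$, with coordinate $\tau$. Choose a smooth equivariant model $\mathcal Y$ dominating both $\mathcal X$ and $X\times\mathbb P^1$, and isomorphic to them away from $\tau=0$. Write
$$\mathcal Y_0=\sum b_iY_i,\qquad \mathcal L=L+\sum b_ic_iY_i,\qquad m_i=b_i\,\frac{Y_i\cdot\mathcal L^n}{L^n}.$$
Then $m_i\ge0$ and $\sum m_i=1$. Call $i$ *essential* if $m_i>0$, that is, if $Y_i$ comes from a component of $\mathcal X_0$.

We recall the following from [BHJ17, §§4, 7]. The restriction $v_i$ of $b_i^{-1}\operatorname{ord}_{Y_i}$ to $\mathbb C(X)$ is trivial or a rational multiple of a divisorial valuation. With $A$ the log discrepancy,
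$$K^{\log}:=K_{\mathcal Y/\mathbb P^1}+\mathcal Y_{0,\rm red}-\mathcal Y_0=K_X+\sum b_iA(v_i)Y_i .\tag{4.1}$$
Put
$$\mathbf E=\frac{\mathcal L^{n+1}}{(n+1)L^n},\qquad \mathbf M=\frac{K^{\log}\cdot\mathcal L^n}{L^n}-\frac{nK_X\cdot L^{n-1}}{L^n}\,\mathbf E .$$
Then $\mathrm{DF}\ge\mathbf M$, with equality exactly when $\mathcal X_0$ is reduced. Neither invariant changes if we add a multiple of $\mathcal Y_0$ to $\mathcal L$.

Let $\mathcal F\subset T_{\mathcal Y}$ be the kernel of the differential of $\mathcal Y\to B\times\mathbb P^1$. It is a saturated foliation of rank $3$. Put $K_{\mathcal F}=(\det\mathcal F)^*$. This bundle equals $K_X$ away from $\mathcal Y_0$.

Let $\omega_B$ be a nonzero holomorphic $d$-form on $B$. Then $\omega_B\wedge d\tau/\tau$ is a rational section of $K_{\mathcal Y}-K_{\mathcal F}$, with divisor $\sum o_iY_i-\mathcal Y_\infty$. Here $o_i\ge-1$. The residue along $Y_i$ is $\pm b_i\omega_B|_{Y_i}$, so $o_i=-1$ exactly when $Y_i$ dominates $B$. Thus
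$$\mathbf H:=\frac{(K^{\log}-K_{\mathcal F})\cdot\mathcal L^n}{L^n}=\sum_i\frac{(o_i+1)m_i}{b_i}\ \ge0,\tag{4.2}$$
and $\mathbf H=0$ if and only if every essential $Y_i$ dominates $B$.

Put $\mathcal L_t=\mathcal L+tK_{\mathcal F}$. After adding a multiple of $\mathcal Y_0$, we may assume that $\mathcal L$ is nef and big, and that $\mathcal L_t-L^{(t)}\ge\mathcal Y_0$ for $0\le t\le\frac16$.

By [BFJ09, Theorem A], the volume is differentiable at the nef and big class $\mathcal L$, with differential $(n+1)\mathcal L^n$. Therefore
$$\mathbf M=\mathbf H+\frac d{dt}\Big|_{t=0}\frac{\operatorname{vol}(\mathcal L_t)}{(n+1)\,(L^{(t)})^n}.\tag{4.3}$$

### 4.2. Concave transforms

From now on $k$ is sufficiently divisible. For $0\ne s\in H^0(X,kL^{(t)})$, let $\lambda_t(s)\ge k$ be the largest integer $j$ such that $\tau^{-j}s$ is a section of $k\mathcal L_t$. The sections $\tau^{-j}s$ with $0\le j\le\lambda_t(s)$ span $H^0(\mathcal Y,k\mathcal L_t)$. Since $\mathcal X$ is normal,
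$$\lambda_0(s)=\Big\lfloor\min_{i\text{ essential}}\big(v_i(s)+kc_i\big)\Big\rfloor .\tag{4.4}$$

The closure of the set of points $(\hat\nu(s),j)/k$ with $0\le j\le\lambda_t(s)$ is an Okounkov body of $\mathcal L_t$. It has the form
$$\widehat O_t=\{(u,y,\lambda):(u,y)\in O_t,\ 0\le\lambda\le g_t(u,y)\},$$
with $g_t$ bounded and concave. We use three standard properties [BC11; KK12, §1].

**(O1)** The volume of $\widehat O_t$ is $\operatorname{vol}(\mathcal L_t)/(n+1)!$.

**(O2)** If $Z$ is a compact subset of the interior of $\widehat O_t$, then for large divisible $k$ every lattice point of $kZ$ occurs as some $(\hat\nu(s),j)$ in degree $k$. In particular these points equidistribute.

**(O3)** Multiplying sections gives $(1-\theta)\widehat O_t+\theta\widehat O_{t'}\subset\widehat O_{(1-\theta)t+\theta t'}$ for rational $\theta\in[0,1]$.

For $u\in\Delta$ and $|x|<1$ define
$$f_t(u)=\int_{[0,1]^d}g_t\big(ru,y_\alpha(ru_2)\big)\,d\alpha,\qquad a_t(x)=\text{mean of $f_t$ over }\Delta_x .$$
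Write $f=f_0$ and $a=a_0$. The point $(ru,y_\alpha(ru_2))$ is affine in $u$, and also affine in $t$. So $f_t$ is concave. By (O3) and $g_{1/6}\ge0$,
$$f_t\ge(1-6t)f .\tag{4.5}$$

**The function $a_t$ is the same for $\nu'$ and $\nu''$.** Indeed, by (V1), the number of points $(\hat\nu(s),j)$ in degree $k$ with prescribed $(u_1,u_2)$ is the same for both valuations. By (O2) the two bodies have the same $u_2$-marginal, and the marginal densities are continuous in the interior.

Using $\nu'$ and (V4), we see that $a$ is concave on $(0,1)$ and on $(-1,0)$. By (O1),
$$\frac{\operatorname{vol}(\mathcal L_t)}{(n+1)(L^{(t)})^n}=\int_{-1}^1a_t\rho_t\,dx,\qquad \rho_t(x)=\frac{(1-r^2x^2)(1-|x|)^2}{\frac23-\frac{r^2}{15}} .\tag{4.6}$$

### 4.3. The Wronskian inequality

**Lemma 4.1.** *At every interior point $u\in\Delta$ where $f$ is differentiable,*
$$\liminf_{t\downarrow0}\frac{f_t(u)-f(u)}t\ \ge\ 3\,\nabla f(u)\cdot(\kappa-u).$$

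*Proof.* Fix a small rational $t>0$. Let $\Sigma\subset\operatorname{int}\Delta$ be a rational translate of $4t$ times the standard simplex, with barycentre $\bar u$. We claim that for $\alpha\in(0,1)^d$,
$$g_t\big(\bar u-3t\kappa,\ y_\alpha(\bar u_2)\big)\ \ge\ \operatorname*{mean}_{p\in\Sigma}\ g_0\big(p,y_\alpha(p_2)\big).\tag{4.7}$$

Put $\ell=4tk$. The simplex $k\Sigma$ contains $R=\binom{\ell+3}3$ lattice points $p$. By (O2), for each of them there is a section $\tau^{-j_p}s_p$ of $k\mathcal L$ with
$$\hat\nu(s_p)=\big(p,\ ky_\alpha(p_2/k)+O(1)\big),\qquad j_p\ge k\,g_0\big(p/k,y_\alpha(p_2/k)\big)-o(k),$$
uniformly in $p$.

Outside codimension two, $\mathcal F$ is a subbundle of $T_{\mathcal Y}$. There, the bundle of $\ell$-jets of $k\mathcal L$ along the leaves has graded pieces $\operatorname{Sym}^i\mathcal F^*\otimes\mathcal L^{k}$ for $0\le i\le\ell$. It has rank $R$ and determinant
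$$Rk\mathcal L+\tfrac{R\ell}4K_{\mathcal F}=Rk\,\mathcal L_t .$$
So the determinant of the jets of our $R$ sections is a section of $Rk\mathcal L_t$. It extends over the codimension two locus. Since $\tau$ is constant along leaves, this section is $\tau^{-\sum j_p}W$, where $W$ is the Wronskian of the $s_p$ along the fibres of $\pi$.

We compute $\hat\nu(W)$ using the commuting $\mathbb K$-derivations $\vartheta_i=\eta_i\,\partial/\partial\eta_i$:
$$W=\det\big(\vartheta^I(s_p/w_3^k)\big)_{|I|\le\ell,\ p}\cdot w_3^{Rk}\,\Omega^{Rkt}.$$
If $s_p/w_3^k=c_p\eta^p+\text{higher terms}$, with $c_p\in\mathbb K$, the determinant equals
$$\det(p^I)\Big(\prod_pc_p\Big)\eta^{\sum p}+\text{higher terms}.$$
A polynomial of degree at most $\ell$ that vanishes at all lattice points of $k\Sigma$ is zero. So $\det(p^I)\ne0$, and (V3) gives
$$\hat\nu(W)=\sum_p\hat\nu(s_p)-Rkt\,(3\kappa,0).$$
Thus $(\hat\nu(W),\sum j_p)/(Rk)\in\widehat O_t$. Letting $k\to\infty$ proves (4.7). By continuity of $g_0$ in the interior and closedness of $\widehat O_t$, it also holds for real translates $\Sigma$.

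Now take $\bar u=u+3t(\kappa-u)$. Then $\bar u-3t\kappa=ru$ and $\bar u_2=ru_2$. Integrating (4.7) over $\alpha$ gives $f_t(u)\ge\operatorname{mean}_\Sigma f$. Since $\Sigma$ lies within $O(t)$ of $u$, this mean is $f(u)+3t\nabla f(u)\cdot(\kappa-u)+o(t)$. ∎

Put $\dot a=\liminf_{t\downarrow0}(a_t-a)/t$, and put $\bar a(x)=\frac12(a(x)+a(-x))$ for $0<x<1$.

**Lemma 4.2.** *For almost every $x\in(-1,1)$,*
$$\dot a(x)\ge-3x\,a'(x)\qquad\text{and}\qquad \dot a(x)\ge3\big(\bar a(\tfrac12)-a(x)\big).$$

*Proof.* By (4.5), Fatou's lemma applies. So for either valuation, $\dot a(x)/3$ is at least the mean of $\nabla f(u)\cdot(\kappa-u)$ over $\Delta_x$.

For the first inequality use $\nu'$. Suppose $x>0$; the other case is symmetric. Write $u=xe+(1-x)\sigma$, with $e=(0,1,0)$ and $\sigma\in\Delta_0'$. Then
$$\kappa-u=-x(e-\sigma)+(\kappa-\sigma).$$
The mean of $\nabla f(u)\cdot(e-\sigma)$ is $a'(x)$. By concavity,
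$$(1-x)\,\nabla f(u)\cdot(\kappa-\sigma)\ge f\big(xe+(1-x)\kappa\big)-f(u).$$
The right side has nonnegative mean by Jensen's inequality, because $xe+(1-x)\kappa$ is the barycentre of $\Delta'_x$.

For the second inequality use $\nu''$. Concavity gives $\nabla f(u)\cdot(\kappa-u)\ge f(\kappa)-f(u)$. By (V4) and Jensen's inequality, $f(\kappa)\ge\bar a(\frac12)$. ∎

### 4.4. An inequality in one variable

Put
$$p_0(x)=(1-x)^2(1-x^2),\qquad p_1(x)=\tfrac19(1-x)^2(20x^2-2).$$

**Lemma 4.3.** *For every bounded concave function $\phi$ on $(0,1)$,*
$$I(\phi):=\int_0^1\Big(p_0\max\big\{-x\phi',\ \phi(\tfrac12)-\phi\big\}+p_1\phi\Big)dx\ \ge0,$$
*with equality only if $\phi$ is constant.*

*Proof.* The function $b=-\phi'$ is nondecreasing and integrable. We have $\int_0^xp_1=-\frac29x(1-x)^3(1+2x)$. Put
$$\Psi(x)=xp_0(x)+\int_0^xp_1=\tfrac19x(1-x)^3(7+5x),\qquad U(x)=-xb(x)-\int_x^{1/2}b .$$
Integration by parts gives
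$$I(\phi)=\int_0^1\Psi b+\int_0^1p_0\max\{0,U\}.$$
Direct integration gives $\int_0^1\Psi=\frac{13}{270}$, $\int_0^{1/2}p_0=\frac{11}{40}$ and $\int_0^1p_0=\frac3{10}$.

Choose $x_0\in(0,\frac12)$ with $\int_0^{x_0}p_0=\frac{13}{135}$. By Fubini's theorem,
$$I(\phi)\ge\int_0^1\Psi b+\int_0^{x_0}p_0U=\int_0^1\Phi'b,$$
where
$$\Phi(y)=\int_0^y\Psi-\min\{y,\tfrac12\}\int_0^{\min\{y,x_0\}}p_0 .$$
The function $\Phi$ is Lipschitz, and $\Phi(0)=\Phi(1)=0$. It is negative on $(0,1)$:

- If $y\le x_0$, this follows from $\Psi(x)<xp_0(x)$.
- If $x_0\le y\le\frac12$, use $\Psi(x)\le\frac79x(1-x)^2$. This gives $\frac1y\int_0^y\Psi\le\frac79\big(\frac y2-\frac{2y^2}3+\frac{y^3}4\big)$. The cubic increases on $[0,\frac12]$, so the bound is at most $\frac{77}{864}<\frac{13}{135}$.
- If $y\ge\frac12$, then $\Phi(y)=-\int_y^1\Psi$.

Since $b$ is monotone and integrable, $\Phi b\to0$ at both endpoints. Hence $I(\phi)\ge-\int\Phi\,db\ge0$, and $I(\phi)>0$ unless $b$ is constant.

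For constant $b$ we have $U=-b/2$, so $I(\phi)=\frac{13}{270}b+\frac3{20}\max\{0,-b\}$. This is positive unless $b=0$. ∎

**Proposition 4.4.** *Every normal ample test configuration satisfies*
$$\mathrm{DF}\ \ge\ \mathbf M\ \ge\ \mathbf H+10\,I(\bar a)\ \ge\ 0 .$$

*Proof.* From (4.6), $\rho_0(x)=\frac53p_0(|x|)$ and $\partial_t\rho_t(x)|_{t=0}=5p_1(|x|)$. By (4.3), (4.5) and Fatou's lemma,
$$\mathbf M-\mathbf H\ge\int_{-1}^1\Big(\tfrac53p_0(|x|)\,\dot a+5p_1(|x|)\,a\Big)dx .$$
Pair $x$ with $-x$ and apply Lemma 4.2. The last inequality follows from (4.2) and Lemma 4.3. ∎

## 5. The equality case

Assume $\mathrm{DF}=0$. By Proposition 4.4 and (4.6):

- $\mathcal X_0$ is reduced and $\mathbf M=0$;
- every essential $v_i$ is trivial on $\mathbb K$;
- $\bar a$ is constant, equal to $c:=\mathbf E$.

In particular $f$ has mean $c$ over $\Delta$. Fix either valuation $\nu$. We show that the configuration is trivial.

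### Step 1. The filtration comes from a weighted flag on the generic fibre

The *mean* of a linearly bounded multiplicative filtration of $\bigoplus_kS_k\otimes\overline{\mathbb K}$ is the limit of its average weight in degree $k$, divided by $k$. It equals the mean over $\Delta$ of its concave transform [BC11]. If the filtration dominates $\lambda_0$ on global sections, its transform at $u$ dominates $g_0(u,y)$. Therefore:

$(*)$ *Every such filtration that dominates $\lambda_0$ has mean at least $c$.*

For a rational cocharacter $\xi$ of $G_{\overline{\mathbb K}}$, let $\mathrm{wt}_\xi(s)$ be the least $\xi$-weight occurring in $s$. This filtration has mean zero. For a valuation $v$ on $Q_{\overline{\mathbb K}}$, let $S(v)$ be the mean of the filtration by $v$. We use the following known fact.

$(**)$ *If $v$ is trivial or a rational multiple of a divisorial valuation, then $A(v)\ge3S(v)$. If equality holds, then $v(s)=\mathrm{wt}_\xi(s)+kS(v)$ in every degree $k$, for some rational cocharacter $\xi$.*

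Indeed, $\overline{\mathbb K}\cong\mathbb C$ as a field, and the quadric is Kähler–Einstein, hence K-polystable [Ber16]. The inequality is the valuative criterion [Fuj19, Li17]. By [BX19, Theorem 4.1], a divisor attaining equality induces a special test configuration with zero Futaki invariant. This must be a product.

For $\varepsilon\ge0$ put
$$e(\varepsilon)=\frac{(\mathcal L+\varepsilon\Theta)^{n+1}}{(n+1)(L+\varepsilon\Theta)^n}.$$
Substitute $K_X\equiv-3L+3\Theta$ and (4.1) into the definition of $\mathbf M$. This gives
$$0=\mathbf M=\sum_im_i\big(A(v_i)+3c_i-3c\big)+3e'(0).\tag{5.1}$$

We claim $e'(0)\ge0$. For rational $\varepsilon>0$, multiply by sections of powers of $\Theta$. This shows that the concave transform of $\mathcal L+\varepsilon\Theta$ at $(u,y_\alpha(u_2)+2\varepsilon\alpha)$ is at least $g_0(u,y_\alpha(u_2))$. These points fill the Okounkov body of $L+\varepsilon\Theta$. So $e(\varepsilon)$ is at least the mean of $a$ for the even density $((1+\varepsilon)^2-x^2)(1-|x|)^2$. That mean is $c=e(0)$, which proves the claim.

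Let $i$ be essential, and let $\bar v$ be any extension of $v_i$ to $Q_{\overline{\mathbb K}}$. Then $A(\bar v)=A(v_i)$. By (4.4), $(*)$ and $(**)$,
$$c\le S(\bar v)+c_i\le\tfrac13A(v_i)+c_i .$$
By (5.1) both inequalities are equalities. So $\bar v+kc_i=\mathrm{wt}_\xi+kc$ in degree $k$, for some $\xi$.

This filtration does not depend on $i$ or $\bar v$. To see this, take two of them. Two parabolic subgroups contain a common maximal torus, so the filtrations are defined by cocharacters $\xi,\xi'$ of one torus. Their minimum still dominates $\lambda_0$. If $\xi\ne\xi'$, the minimum has mean strictly less than $c$, contradicting $(*)$.

The common filtration, written $\mathrm{wt}+kc$, is therefore Galois invariant. It comes from a weighted isotropic flag of $E_{\mathbb K}$. By the Bruhat decomposition there is an adapted $\mathbb K$-frame $w$ that diagonalizes it. In this frame the monomial of value $u$ has weight $\xi\cdot u:=\xi_1u_1+\xi_2u_2$, for some $\xi\in\mathbb Q^2$.

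Since $\mathcal X_0$ is reduced, the floor in (4.4) is unnecessary. Moreover $g_0(u,y)\le c+\xi\cdot u$, and both sides have mean $c$ with respect to $du\,d\alpha$. Hence
$$\lambda_0=\mathrm{wt}+kc,\qquad g_0(u,y)=c+\xi\cdot u\quad\text{on }\operatorname{int}O_0 .\tag{5.2}$$
If $\xi=0$, the configuration is trivial. We assume $\xi\ne0$ and derive a contradiction.

### Step 2. The flag extends over $B$ in constant position relative to $F_\bullet$

Let $Z\subset B$ be a prime divisor, with local ring $\mathfrak o$. Let $\Lambda_k\subset S_k$ be the stalk of $\pi_*(k\zeta)$ at the generic point of $Z$. Rescale $w$ by $T(\mathbb K)$ so that the image of each $w_i$ generates $F_i/F_{i-1}$ there. Put $S_k^\theta=\{\mathrm{wt}\ge\theta\}$.

For $u\in k\Delta\cap\mathbb Z^3$ with $\xi\cdot u\ge\theta$, let $\delta_k(u,\theta)$ be the least order along $Z$ of the leading coefficient of an element of $S_k^\theta\cap\Lambda_k$ of value $u$. Clearing denominators in the monomials gives $0\le\delta_k\le C_1k$ for a constant $C_1$. Put
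$$\mathcal D_k=\int_{\mathbb R}\ \sum_{\xi\cdot u\ge\theta}\delta_k(u,\theta)\,d\theta .$$
The integrand vanishes outside an interval $|\theta|\le C_2k$. We evaluate $\mathcal D_k$ in two ways.

*First, $\mathcal D_k=o(k^5)$ along divisible $k$.* Fix $\theta$, and let $u/k$ range in a compact subset of $\operatorname{int}\Delta\cap\{\xi\cdot u>\theta\}$. Consider the global sections of $kL$ with $\nu\ge u$ and $\mathrm{wt}\ge k\theta$. By (5.2) and (O2), their coefficients at $u$ form a subspace of $H^0(B,M_{k,u_2})$ of codimension $o(k^d)$, uniformly in $u$.

All factors of $M_{k,u_2}$ have degree at least a fixed positive multiple of $k$. So for fixed $\varepsilon>0$, vanishing to order $\varepsilon k$ at a point of $Z$ imposes at least $c_\varepsilon k^d$ conditions, with $c_\varepsilon>0$. Hence $\delta_k(u,k\theta)=o(k)$ uniformly on the compact set. With the bound $\delta_k\le C_1k$, this gives $\sum_u\delta_k(u,k\theta)=o(k^4)$. Dominated convergence proves the assertion.

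*Second, we compute $\mathcal D_k$ exactly.* Let $P_\xi$ be the parabolic subgroup of the weighted flag. The variety $G/P_\xi$ is proper, and $G\to G/P_\xi$ is Zariski locally trivial. So there is a standard $\mathfrak o$-frame $w'$ that diagonalizes the weighted flag with the same weights as $w$. Write $w'=gw$ with $g\in P_\xi(\mathbb K)$.

The lattice $S_k^\theta\cap\Lambda_k$ is spanned by the monomials in $w'$ of weight at least $\theta$. It also has a basis that is triangular for $\nu$, whose leading coefficients have orders $\delta_k(u,\theta)$. Comparing determinants,
$$\sum_{\xi\cdot u\ge\theta}\delta_k(u,\theta)=\operatorname{ord}_Z\det\big(g|_{S_k^\theta}\big).$$
This determinant is the character of $P_\xi$ whose restriction to $T$ is $\sum_{\xi\cdot u\ge\theta}(u_1,u_2)$. The map $\chi\mapsto\operatorname{ord}_Z\chi(g)$ is additive on characters, so it is given by pairing with some $\mu\in\mathbb R^2$, independent of $k$ and $\theta$.

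The weights of $S_k$ are invariant under sign changes and under exchange of the two coordinates. Integrating in $\theta$ therefore gives, for every $k\ge1$,
$$\mathcal D_k=\sum_u(\xi\cdot u)(\mu\cdot u)=(\xi\cdot\mu)\sum_uu_1^2 .$$

The last sum grows like $k^5$. So $\xi\cdot\mu=0$, and hence $\mathcal D_1=0$. All $\delta_1(u,\theta)$ therefore vanish. This means that the numbers $\dim(S_1^\theta\cap F_i)$ do not jump when the flag is specialized to the generic point of $Z$.

These numbers determine the Bruhat cell in $G/P_\xi$. Since $Z$ was arbitrary, outside codimension two the flag is a section of the bundle with fibre one fixed Bruhat cell. That bundle is affine over $B$, so the section extends to all of $B$. The Borel group acts transitively on the cell, and its orbit map has a section. Hence near every point of $B$ there is an adapted frame in which $\mathrm{wt}$ is diagonal with weights
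$$(\xi_1,\ \xi_2,\ 0,\ -\xi_2,\ -\xi_1).$$

### Step 3. The graded ring is not finitely generated

Let $E'=\operatorname{gr}_{\mathrm{wt}}E$. Let $X'\to B$ be its quadric bundle, and put $L'=\zeta+\Theta+P$ on $X'$.

By Step 2, $\mathrm{wt}$ filters $\pi_*(kL)$ by subbundles, each an iterated extension of bundles $M_{k,j}$. Their $H^1$ vanishes by (2.1). Thus
$$\operatorname{gr}_{\mathrm{wt}}H^0(X,kL)=H^0(X',kL'),$$
compatibly with products. By (5.2), a Veronese subring of the section ring of $L'$ is the homogeneous coordinate ring of $\mathcal X_0$. It is therefore finitely generated.

The bundle $L'$ is nef, since $E'\otimes\Theta$ is an iterated extension of nef line bundles. It is big, since $h^0(kL')=h^0(kL)$. A nef and big line bundle on a normal projective variety whose section ring is finitely generated is semiample [Laz04, Theorem 2.3.15]. So $L'$ is semiample.

On the other hand, the transition matrices of $E'$ are triangular and preserve each $\xi$-weight space. If $i$ is the largest index of a given weight, the coefficient of $w_i$ defines a surjection $E'\to F_i/F_{i-1}$.

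- If $\xi_1\ne\xi_2$, take $i=4$. The quotient is $N^{-1}$.
- If $\xi_1=\xi_2\ne0$, take $i=2$. The quotient is $N$.

Both coordinate points lie on the quadric. So $X'\to B$ has a section on which $L'$ restricts to $N^{\pm1}\otimes\Theta\otimes P$. On one elliptic factor of $B$ this bundle is $P_0$, which has degree zero and is non-torsion. This contradicts semiampleness.

Hence $\xi=0$, and Theorem A(1) is proved. ∎

## 6. Proof of Theorem A(3)–(5)

We first make a numerical observation. Suppose a flagged orthogonal bundle on $B\times\mathbb P^1$ has successive quotients
$$\mathcal O(\epsilon),\quad N(\epsilon),\quad\mathcal O,\quad N^{-1}(-\epsilon),\quad\mathcal O(-\epsilon),$$
where $\epsilon=\pm1$ and the twists come from $\mathbb P^1$. Let $\mathcal Z$ be its quadric bundle, and put $\mathcal L=\zeta+\Theta+P$. By (V2),
$$\chi(\mathcal Z,k\mathcal L)-\chi(X,kL)=\epsilon\sum_{u\in k\Delta\cap\mathbb Z^3}(u_1+u_2)\,\chi(M_{k,u_2})=0 .\tag{6.1}$$
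The sum vanishes because the weights are symmetric under negation and $\chi(M_{k,j})$ is even in $j$. By Riemann–Roch,
$$\mathcal L^{n+1}=K_{\mathcal Z/\mathbb P^1}\cdot\mathcal L^n=0 .\tag{6.2}$$

### 6.1. An arc of CM weight zero

Use $h_z$ to glue the family (2.2) to the constant family over $\mathbb P^1\setminus\{0\}$. Since $h_z$ is triangular with diagonal $t_z$, we obtain a smooth polarized family $\varpi:\mathcal Z\to\mathbb P^1$ of the above type.

Fix $k$ so large that $k\mathcal L$ is relatively very ample and its positive powers have no higher direct images. By (6.1) and (6.2), the line bundles
$$\det\varpi_*(mk\mathcal L)\quad(m\ge1),\qquad\langle\mathcal L^{n+1}\rangle,\qquad\langle K_{\mathcal Z/\mathbb P^1},\mathcal L^n\rangle\tag{6.3}$$
have degree zero. The last two are Deligne pairings. Each has a constant trivializing section over $\mathbb P^1\setminus\{0\}$. Because the degree is zero, **this section extends over $0$ without zero or pole**.

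Choose a frame of $\varpi_*(k\mathcal L)$ near $0$. It differs from a constant frame by a matrix $\sigma_z$ whose determinant is a unit at $0$. After rescaling one frame vector, $\det\sigma_z=1$. In the Hilbert scheme, $\sigma_zX\to X_0$. Since $(X_0,kL_0)\not\cong(X,kL)$ by Lemma 2.2, we have $\|\sigma_z\|\to\infty$.

*Hilbert and Chow stability.* For large $m$, the Hilbert vector is the map
$$\textstyle\bigwedge^{h^0(mkL)}\operatorname{Sym}^m\varpi_*(k\mathcal L)\to\det\varpi_*(mk\mathcal L).$$
Read it in the frame near $0$ and in the constant trivialization of the target. We find that $\sigma_z\cdot\mathrm{Hilb}_m(X)$ converges to a nonzero Hilbert vector of $X_0$. So the orbit of $\mathrm{Hilb}_m(X)$ is not closed, for every large $m$, and $X$ is not Hilbert stable. Chow stability implies Hilbert stability (see [RT07]), so $X$ is not Chow stable either.

*CM-stability.* The frame near $0$ defines a smooth, fibrewise positive metric on $\mathcal L$, and hence a smooth metric on $K_{\mathcal Z/\mathbb P^1}$. The induced metrics on the two Deligne pairings are continuous at $0$. The K-energy and the Monge–Ampère energy $\mathcal E$ of $\varphi_{\sigma_z}$ are, up to constants, linear combinations of the log norms of the two constant sections [PRS08, BHJ19]. So both stay bounded as $z\to0$.

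Normalize $\varphi_\sigma=\frac1k\log\big(\sum|\sigma s_i|^2/\sum|s_i|^2\big)$, where $(s_i)$ is the constant frame. Then $\sup\varphi_{\sigma_z}\ge\frac2k\log\|\sigma_z\|-O(1)$. Since $J=\sup\varphi-\mathcal E+O(1)$, we get
$$J(\varphi_{\sigma_z})\to\infty,\qquad\mathcal M(\varphi_{\sigma_z})=O(1).$$
This proves (3).

By [Don01], a polarized cscK manifold with finite $\operatorname{Aut}(X,L)$ is Chow stable at every large level. So (4) follows from (2) and (3).

### 6.2. Torsion twists

The manifold $X$ does not depend on $P_0$, and $L$ is ample for every $P_0\in\operatorname{Pic}^0(C)$. For (5), it remains to show that $(X,L)$ is not K-stable when $P_0$ is torsion.

Conjugate the cocycle $n_{ij}$ by $t_\tau$ and let $\tau\to0$. This gives a smooth equivariant degeneration $(\mathcal Z,\mathcal L)$ of $(X,L)$. Its central fibre $X'$ is the quadric bundle of $F_2\oplus\mathcal O\oplus E/F_3$. The initial terms of global sections on $X$, for the weight $\xi=(1,1)$, are sections on $X'$ that extend over the part of $\mathcal Z$ above $\mathbb A^1$. Take $k$ large with $P_0^k$ trivial.

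The initial terms of weight $-k$ are the restrictions of sections of $kL$ to $\mathbb P(E/F_3)\subset X$. Since $kL$ is base point free, their common zeros on $X'$ lie in $\{w_4=w_5=0\}$.

The terms of weight $k$ form $H^0(\operatorname{Sym}^kF_2\otimes(\Theta\otimes P)^k)$. This space contains $w_1^kH^0(M_{k,0})$. It surjects onto $H^0(M_{k,k})$ by taking the coefficient of $w_2^k$, because the other graded pieces are ample. Both $M_{k,0}$ and $M_{k,k}$ are now globally generated. So the common zeros of these terms lie in $\{w_1=w_2=0\}$.

The quadric has no point with $w_1=w_2=w_4=w_5=0$. Hence $\mathcal L$ is relatively semiample. Its ample model is a normal test configuration. It is nontrivial, since both weights $\pm k$ occur, and it has $\mathrm{DF}=0$ by (6.2) and the projection formula. This completes the proof of Theorem A. ∎

## 7. Proof of Proposition B

Along a one-parameter subgroup, the Paul–Tian asymptotics [PT06] bound $\mathcal M$ above by a positive multiple of $\mathrm{DF}\cdot\log|\tau|^{-1}$, plus a constant. So CM-semistability at all large levels implies K-semistability.

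Conversely, let $(X,L)$ be K-semistable. By [Tru26] and [Li22], $\mathcal M$ has nonnegative slope along every finite energy geodesic ray; see [TZ26, Corollary 2.3]. It follows that for every $\varepsilon>0$,
$$\mathcal M\ge-\varepsilon J-C_\varepsilon .\tag{7.1}$$
Otherwise there would be $\varepsilon'>0$ and potentials $\varphi_j$ with $\mathcal E(\varphi_j)=0$, $d_1(0,\varphi_j)\to\infty$ and $\mathcal M(\varphi_j)\le-\varepsilon'd_1(0,\varphi_j)$. By convexity, lower semicontinuity and compactness of bounded sublevel sets of $\mathcal M$ [BDL17], the geodesics from $0$ to $\varphi_j$ would subconverge to a ray of negative slope.

Fix a large level $k$. By [Pau12] there are nonzero vectors $v,w$ in finite-dimensional representations of $\mathrm{SL}(H^0(X,kL))$, and a constant $c>0$, such that
$$\mathcal M(\varphi_\sigma)=c\log\frac{\|\sigma w\|^2}{\|\sigma v\|^2}+O(1).$$
The function $R\mapsto\min_{\|\sigma\|\le R}\|\sigma w\|^2/\|\sigma v\|^2$ is positive, nonincreasing and semialgebraic. If it tended to zero, it would be $O(R^{-\delta})$ for some $\delta>0$. Since $J(\varphi_\sigma)\le C\log\|\sigma\|+C$, this would contradict (7.1) for small $\varepsilon$. So $\mathcal M(\varphi_\sigma)$ is bounded below. ∎
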